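\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Mah}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\LARGE\bf The subset sum problem beyond the square root barrier \par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Abstract}

Consider an orbit $D$ of an automorphism of a finite abelian group $G$, and write $N(i,g)$ for the number of $i$-element subsets of $D$ with sum $g$. Under mild conditions we prove that $N(i,g)\sim\binom{\#D}{i}/\#G$ for every $g$, as soon as $i$ and $\#D-i$ exceed $(\log \#G)^{1+o(1)}$.

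In particular, the first $m$ power sums of the $i$-element subsets of $\F_p$ are jointly equidistributed for $m\le c\min(i,p-i)/(\log p)^6$. This range is optimal up to the logarithmic factor, whereas the estimates of Li, Wan and others stop at $m\approx\sqrt p$. We deduce the distance distribution of Reed--Solomon codes over $\F_p$ in the same range. We also lower Konyagin's bound $(\log p)^{2+o(1)}$ to $(\log p)^{1+o(1)}$, both for Waring's problem modulo $p$ and for the mixing time of the $ax+b$ Markov chain. The exponent $1$ is best possible. \\

Keywords: subset sum, Reed--Solomon code, Waring's problem, reverse Minkowski theorem.

Classification MSC2020: 11B75, 11T06, 11H06, 94B65, 60J10.

\section{Main theorem}

Throughout this section $T$ is an automorphism of a finite abelian group $G$, and $a\in G$ is such that the elements $a_j=T^ja$, $j\ge0$, generate $G$. We choose an integer $h\ge3$ with $\#G\le2^h$. Let $\Phi_\ell$ be the $\ell$-th cyclotomic polynomial, of degree $\varphi(\ell)$. We choose a real number $B\ge2$ with
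\begin{equation}\label{cyc}
\#\ker\Phi_\ell(T)\le B^{\varphi(\ell)}\qquad\text{for all }\ell\ge1,
\end{equation}
and we put
\[
L=B^2h(\log h)^3.
\]
In our main applications $B=2$ will do. The letters $c,C,c_0,C_1,\ldots$ denote positive absolute constants, and $c,C$ may differ from one theorem to the next.

\begin{definition}
Given integers $0\le i\le n$ and $g\in G$, put $\kappa=\min(i,n-i)$ and
\[
N(i,g)=\#\Big\{S\subseteq\{0,\ldots,n-1\}:\ \#S=i,\ \sum_{j\in S}a_j=g\Big\}.
\]
\end{definition}

If $a_0,\ldots,a_{n-1}$ are distinct, this counts subsets of $D=\{a_0,\ldots,a_{n-1}\}$. We will prove the following.

\begin{theorem}\label{main}
Suppose that $T-1$ is invertible on $G$ and that $\kappa\ge CL(\log L)^2$. Then every $g\in G$ satisfies
\[
N(i,g)=\frac{1+\varepsilon}{\#G}\binom ni\qquad\text{with}\quad|\varepsilon|\le\exp(-c\kappa/L).
\]
\end{theorem}

\begin{remark}
For bounded $B$ the hypothesis reads $\kappa\gg h(\log h)^5$. The conclusion forces $\binom ni\ge\#G$, hence $n\ge\log_2\#G$ and $\kappa\ge\log\#G/\log n$. So only logarithmic factors are lost. Some dependence on $B$ is needed: for $G=\F_p$ and $T=-1$ the sums take at most $i+1$ values.
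\end{remark}

\begin{remark}
For $D=G$ there is an exact formula for $N(i,g)$, due to Li and Wan \cite{LW12}. Kosters \cite{Kos} proved it with characters and also treated $D=G\setminus\{0\}$. For smaller sets $D$, earlier work bounds the contribution of each character separately, usually by Weil's estimate \cite{CW,LW10,ZW,LW20,GL}. Where that estimate is trivial, the closest work we know is that of Konyagin \cite{Kon}, extended to polynomials in \cite{CPR}. It saves a factor $\exp(-\kappa/h^{1+o(1)})$ for each character. As there are about $2^h$ characters, this needs $\kappa$ to be about $h^2$. We gain a factor $h^{1-o(1)}$ by bounding all characters together.
\end{remark}

Write $\hat G=\mathrm{Hom}(G,\R/\Z)$ and $\e(x)=\exp(2\pi\sqrt{-1}\,x)$, and let $\|x\|$ be the distance from $x$ to $\Z$. As in \cite{Kos}, orthogonality of characters gives
\begin{equation}\label{gen}
\sum_{i=0}^nN(i,g)Y^i=\frac1{\#G}\sum_{\chi\in\hat G}\e(-\chi(g))\prod_{j=0}^{n-1}\big(1+\e(\chi(a_j))Y\big).
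\end{equation}
For $\chi\in\hat G$ and $t\ge1$ we put
\[
E_t(\chi)=\sum_{j=0}^{t-1}\|\chi(a_j)\|^2.
\]

\begin{lemma}\label{fourier}
If $T-1$ is invertible and $0<i<n$, then
\[
\left|\frac{\#G\cdot N(i,g)}{\binom ni}-1\right|\le\sqrt{8\kappa}\,\sum_{\chi\ne0}\exp\Big(-\frac\kappa nE_{n-1}(\chi)\Big).
\]
\end{lemma}

\begin{proof}
Put $\alpha=i/n$ and $r=\alpha/(1-\alpha)$. For real $u$ we have
\[
|1+r\e(u)|^2=(1+r)^2\big(1-4\alpha(1-\alpha)\sin^2\pi u\big).
\]
Since $|\sin\pi u|\ge2\|u\|$ and $\alpha(1-\alpha)\ge\kappa/(2n)$, it follows that
\[
|1+r\e(u)|\le(1+r)\exp(-4\kappa\|u\|^2/n).
\]
Let $Y=r\e(\theta)$ and $u_j=\theta+\chi(a_j)$. Then
\[
4\sum_{j=0}^{n-1}\|u_j\|^2\ge\sum_{j=0}^{n-2}\|u_{j+1}-u_j\|^2=E_{n-1}\big(\chi\circ(T-1)\big).
\]
By Cauchy's estimate on $|Y|=r$, the coefficient of $Y^i$ in the product in \eqref{gen} has absolute value at most
\[
r^{-i}(1+r)^n\exp\Big(-\frac\kappa nE_{n-1}\big(\chi\circ(T-1)\big)\Big).
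\]
A standard form of Stirling's formula \cite[Chapter 10, Lemma 7]{MS} gives
\[
r^{-i}(1+r)^n=\alpha^{-i}(1-\alpha)^{-(n-i)}\le\sqrt{8n\alpha(1-\alpha)}\binom ni\le\sqrt{8\kappa}\binom ni.
\]
The character $\chi=0$ contributes the main term, and $\chi\mapsto\chi\circ(T-1)$ permutes the other characters.
\end{proof}

We will view the sum in Lemma \ref{fourier} as part of a Gaussian sum over a lattice. By a lattice we mean a discrete subgroup $M$ of a Euclidean space, of any rank. Its covolume in $\R M$ is written $\det M$, with $\det0=1$. A sublattice $K\subseteq M$ is saturated if $M/K$ is torsion-free. We use three elementary facts.
\begin{enumerate}
\item[(a)] If $K\subseteq M$ is saturated, then $M/K$ is a lattice for the quotient norm, and $\det M=\det K\cdot\det(M/K)$.
\item[(b)] If a linear map of norm at most $1$ maps a lattice $M$ bijectively onto a lattice $M'$, then $\det M'\le\det M$.
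\item[(c)] Sublattices of $\Z^t$ have determinant at least $1$. For a subspace $V\subseteq\Q^t$ one has $\det(V\cap\Z^t)=\det(V^\perp\cap\Z^t)$.
\end{enumerate}

We also quote two theorems. The first is the reverse Minkowski theorem.

\begin{theorem}[Regev and Stephens-Davidowitz \cite{RS}]\label{rm}
Let $\Lambda\subset\R^t$ be a lattice of rank $t$ all of whose sublattices have determinant at least $1$, and let $\tau=10(\log t+2)$. Then
\[
\sum_{w\in\Lambda\setminus\{0\}}\exp(-\pi\tau^2|w|^2)\le\frac12.
\]
\end{theorem}

The second concerns the Mahler measure $\Mah(Q)=|b|\prod_z\max(1,|z|)$ of a polynomial $Q=b\prod_z(X-z)$. This measure is multiplicative, and by Landau's inequality it is at most the Euclidean norm of the coefficient vector of $Q$.

\begin{theorem}[Dobrowolski \cite{Dob}]\label{dob}
Let $Q\in\Z[X]$ be nonzero of degree at most $h$, where $h\ge3$. If $\log\Mah(Q)\le c_0/(\log h)^3$, then $\pm Q$ is a product of a power of $X$ and cyclotomic polynomials.
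\end{theorem}

Note that $a_0,\ldots,a_{h-1}$ already generate $G$. Indeed, if $a_t$ lies in the subgroup generated by $a_0,\ldots,a_{t-1}$, then this subgroup is stable under $T$ and equals $G$. Otherwise, adjoining $a_t$ at least doubles its order.

For $t\ge h$ we consider the lattice
\[
\Lambda_t=\big\{(v_0,\ldots,v_{t-1})\in\R^t:\ \text{some }\chi\in\hat G\text{ has }v_j+\Z=\chi(a_j)\text{ for all }j\big\}.
\]
The character $\chi$ is determined by $v$, so $\Lambda_t/\Z^t\cong\hat G$. Put $\lambda=\log_2(2B)\ge2$, and for a sublattice $M\subseteq\Lambda_t$ put
\[
\nu(M)=-\log_2\det M-\lambda\rk M.
\]
The index of $M\cap\Z^t$ in $M$ is at most $2^h$, so (c) gives
\begin{equation}\label{nu}
\nu(M)\le h-\lambda\rk M.
\end{equation}
The numbers $(\det M)^2$ are positive integer multiples of $(\#G)^{-2t}$. Therefore $\nu$ attains a maximum $\nu_t$, and $\nu_t\ge\nu(0)=0$. Among the sublattices attaining it, let $M_t$ be one of largest rank, and call this rank $d_t$. Any sublattice attaining the maximum is saturated in $\Lambda_t$, since otherwise saturating it would increase $\nu$.

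Our aim is to show that $M_t=0$ for a fairly small $t$. Let $P,P':\R^{t+1}\to\R^t$ be the maps which delete the last and the first coordinate respectively. Both have norm $1$. Both send $\Lambda_{t+1}$ into $\Lambda_t$: the first keeps $\chi$, and the second replaces it by $\chi\circ T$.

\begin{lemma}\label{funct}
For $t\ge h$, both $P(M_{t+1})$ and $P'(M_{t+1})$ are contained in $M_t$.
\end{lemma}

\begin{proof}
Let $f$ be $P$ or $P'$. Put $K=M_{t+1}\cap f^{-1}(M_t)$ and $M'=M_t+f(M_{t+1})$. Then $f$ induces an isomorphism $M_{t+1}/K\to M'/M_t$. These groups are torsion-free because $M_t$ is saturated, and the induced map has norm at most $1$ for the quotient norms. By (a) and (b),
\[
\nu(M')-\nu(M_t)\ge\nu(M_{t+1})-\nu(K)\ge0.
\]
So $M'$ also attains the maximum $\nu_t$. By the choice of $M_t$ it has rank $d_t$, and as $M_t$ is saturated we get $M'=M_t$.
\end{proof}

\begin{lemma}\label{stab}
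For every integer $t_0\ge h$ there is a $t$ with $t_0\le t\le t_0+h$ such that $P$ is injective on $M_{t+1}$ and $d_{t+1}=d_t$.
\end{lemma}

\begin{proof}
By \eqref{nu} we have $0\le\nu_t+d_t\le h$ for all $t\ge h$. It is therefore enough to show that
\[
\nu_{t+1}+d_{t+1}\le\nu_t+d_t-1
\]
whenever $t$ does not have the required property.

First let $P$ be injective on $M_{t+1}$, with $d_{t+1}\ne d_t$. Lemma \ref{funct} gives $d_{t+1}\le d_t-1$, and (b) gives $\nu_{t+1}\le\nu(P(M_{t+1}))\le\nu_t$.

Now suppose that $P$ is not injective on $M_{t+1}$. Since $a_0,\ldots,a_{t-1}$ generate $G$, the kernel of $P$ on $\Lambda_{t+1}$ is generated by the unit vector $(0,\ldots,0,1)$. This vector lies in $M_{t+1}$, because $M_{t+1}$ is saturated. By (a), the lattice $P(M_{t+1})$ has the same determinant as $M_{t+1}$, and its rank is one less. Hence $\nu_{t+1}\le\nu_t-\lambda\le\nu_t-2$, while Lemma \ref{funct} gives $d_{t+1}\le d_t+1$.
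\end{proof}

\begin{lemma}\label{key}
There is an integer $t$ with $h\le t\le C_1h(\log h)^3$ such that all sublattices of $2B\Lambda_t$ have determinant at least $1$.
\end{lemma}

\begin{proof}
Take $t$ from Lemma \ref{stab} with $t_0=2h+\lceil h(\log h)^3/c_0\rceil$, and write $d=d_t=d_{t+1}$. If $d=0$, then $\nu_t=0$. This says that $\det M\ge(2B)^{-\rk M}$ for every $M\subseteq\Lambda_t$, which is the assertion. So assume that $d\ge1$. By \eqref{nu} we have $d\le h$.

We first show that $V=\Q M_{t+1}$ is the solution space of a linear recurrence. By Lemmas \ref{funct} and \ref{stab}, the map $P:V\to\Q M_t$ is an isomorphism and $P'(V)\subseteq\Q M_t$. So $\sigma=P^{-1}P'$ is an endomorphism of $V$, and $(\sigma v)_j=v_{j+1}$ for $0\le j<t$. It follows that
\[
v_j=(\sigma^jv)_0\qquad(v\in V,\ 0\le j\le t).
\]
Let $Q=\sum_{s=0}^dQ_sX^s$ be the characteristic polynomial of $\sigma$, scaled to have coprime integer coefficients. As $Q(\sigma)=0$, we obtain
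\begin{equation}\label{rec}
\sum_{s=0}^dQ_sv_{j+s}=0\qquad(v\in V,\ 0\le j\le t-d).
\end{equation}

Identify $\R^{t+1}$ with the real polynomials of degree at most $t$. By \eqref{rec} the $t+1-d$ independent vectors $Q,XQ,\ldots,X^{t-d}Q$ lie in $V^\perp$, so they span it. By Gauss's lemma they form a basis of $V^\perp\cap\Z^{t+1}$. Each Gram--Schmidt vector of this basis has the form $RQ$ with $R\in\R[X]$ monic, and so has length at least $\Mah(RQ)\ge\Mah(Q)$. Using (c) we get
\[
\det(V\cap\Z^{t+1})\ge\Mah(Q)^{t+1-d}.
\]

Since $M_{t+1}$ is saturated, $V\cap\Z^{t+1}=M_{t+1}\cap\Z^{t+1}$. The index of this lattice in $M_{t+1}$ is the number of characters $\chi$ that belong to vectors of $M_{t+1}$. By \eqref{rec}, such a character vanishes on $Q(T)a_j$ for $0\le j\le t-d$. As $t-d\ge h$, it vanishes on $Q(T)G$. So the index is at most $\#(G/Q(T)G)=\#\ker Q(T)$. Finally, $\nu_{t+1}\ge0$ means that $\det M_{t+1}\le(2B)^{-d}$. Together these three bounds give
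\begin{equation}\label{both}
(2B)^d\,\Mah(Q)^{t+1-d}\le\#\ker Q(T).
\end{equation}

The right side is at most $2^h$, so $\log\Mah(Q)\le h/(t_0-h)\le c_0/(\log h)^3$. By Theorem \ref{dob}, $\pm Q$ is a product of a power of $X$ and cyclotomic polynomials. The order of the kernel of a composition is at most the product of the orders of the kernels. Since $T$ is invertible, \eqref{cyc} now gives $\#\ker Q(T)\le B^d$. This contradicts \eqref{both}.
\end{proof}

\begin{lemma}\label{sum}
Let $0<\beta\le1$, and let $s$ be an integer with $\beta s\ge C_2L(\log L)^2$. Then
\[
\sum_{\chi\ne0}\exp\big(-\beta E_s(\chi)\big)\le\exp(-c_2\beta s/L).
\]
\end{lemma}

\begin{proof}
Take $t$ from Lemma \ref{key}, so that $B^2t\le C_1L$. If $C_2$ is large then $s\ge t$, and $J=\lfloor s/t\rfloor$ is at least $s/(2t)$. Cutting the orbit into blocks of length $t$ gives $E_s(\chi)\ge\sum_{j<J}E_t(\chi\circ T^{jt})$. By convexity,
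\[
\exp\big(-\beta E_s(\chi)\big)\le\frac1J\sum_{j=0}^{J-1}\exp\big(-\beta JE_t(\chi\circ T^{jt})\big).
\]
Each map $\chi\mapsto\chi\circ T^{jt}$ permutes the nonzero characters. Moreover, $E_t(\chi)$ is the squared length of a shortest vector in the coset of $\Z^t$ in $\Lambda_t$ given by $\chi$. Hence
\[
\sum_{\chi\ne0}\exp\big(-\beta E_s(\chi)\big)\le\sum_{v\in\Lambda_t\setminus\{0\}}\exp(-\beta J|v|^2)\le\sum_{w\in2B\Lambda_t\setminus\{0\}}\exp(-2y|w|^2),
\]
where $y=\beta s/(16C_1L)$. We have $\tau=10(\log t+2)=O(\log L)$, so $y\ge\pi\tau^2$ if $C_2$ is large. Lemma \ref{key}, applied to sublattices of rank one, shows that $|w|\ge1$ in the last sum. Thus $2y|w|^2\ge y+\pi\tau^2|w|^2$. By Lemma \ref{key} we may apply Theorem \ref{rm} to $2B\Lambda_t$, and the sum is at most $\exp(-y)$.
\end{proof}

We now take $\beta=\kappa/n$ and $s=n-1$, so that $\beta s\ge\kappa/2$. For $C\ge2C_2$, Lemmas \ref{fourier} and \ref{sum} show that the relative error in Theorem \ref{main} satisfies
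\[
|\varepsilon|\le\sqrt{8\kappa}\,\exp\big(-c_2\kappa/(2L)\big).
\]
Since $\kappa/L\ge C(\log L)^2$, for large $C$ we also have
\[
\log\sqrt{8\kappa}=\tfrac12\log(8\kappa/L)+\tfrac12\log L\le c_2\kappa/(4L).
\]
Theorem \ref{main} follows with $c=c_2/4$.

\section{Related problems}

Li and Wan came to subset sums from the decoding of Reed--Solomon codes \cite{LW08}. There one prescribes the first $m$ elementary symmetric functions of a subset, and the sum is the case $m=1$. We treat this problem first.

Let $q$ be a prime power and $m\ge1$, and put $h=\max(3,\lceil m\log_2q\rceil)$. Let $D$ be a subgroup of $\F_q^*$, with or without $0$ added, and let $n=\#D$. For example, $D=\F_q$ is allowed. Let $U$ be the multiplicative group of the elements of $\F_q[X]/(X^{m+1})$ with constant term $1$, and let $G\subseteq U$ be the subgroup generated by the elements $1-xX$ with $x\in D$. For $g\in U$ put
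\[
N_D(i,g)=\#\Big\{S\subseteq D:\ \#S=i,\ \prod_{x\in S}(1-xX)=g\Big\}.
\]
This is the number of monic polynomials of degree $i$ which have $i$ distinct roots in $D$ and whose next $m$ coefficients are prescribed. It is zero for $g\notin G$.

\begin{theorem}\label{moment}
Suppose that $\kappa=\min(i,n-i)\ge Ch(\log h)^5$. Then every $g\in G$ satisfies
\[
N_D(i,g)=\frac{1+\varepsilon}{\#G}\binom ni\qquad\text{with}\quad|\varepsilon|\le\exp\Big(-\frac{c\kappa}{h(\log h)^3}\Big).
\]
If moreover $q$ is prime, then $G=U$ has order $q^m$, and prescribing $g$ is the same as prescribing arbitrary values for $\sum_{x\in S}x,\ldots,\sum_{x\in S}x^m$.
\end{theorem}

\begin{proof}
Let $\gamma$ generate $D^*=D\setminus\{0\}$, and let $n^*=\#D^*$. As $n^*\ge2\kappa-1$, for large $C$ we have
\begin{equation}\label{large}
n^*\ge h(1+\log_2n^*)>m.
\end{equation}
Let $T$ be the automorphism $f(X)\mapsto f(\gamma X)$ of $U$, and let $a=1-X$. Then $a_j=1-\gamma^jX$, and these elements generate $G$.

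Filter $U$ by the subgroups $\{f:f\equiv1\bmod X^j\}$. The successive quotients, for $1\le j\le m$, are copies of the additive group $\F_q$, and $T$ acts on the $j$-th as multiplication by $\gamma^j$. For $Q\in\Z[X]$, the kernel of $Q(T)$ on $U$, and hence on $G$, therefore has order at most $q^z$, where
\[
z=\#\{j:\ 1\le j\le m,\ Q(\gamma^j)=0\}.
\]
For $Q=X-1$ we have $z=0$ by \eqref{large}, so $T-1$ is invertible on $G$. Now let $Q=\Phi_\ell$, and let $\ell'$ be the largest divisor of $\ell$ coprime to $q$. The roots of $\Phi_\ell$ in $\F_q$ have order $\ell'$. So either $z=0$, or $\ell'$ divides $n^*$ and $z\le m\ell'/n^*$. In the second case we use the elementary bound $\ell'/\varphi(\ell')\le1+\log_2\ell'$ and \eqref{large} to get
\[
z\log_2q\le h\ell'/n^*\le\varphi(\ell')\le\varphi(\ell).
\]
Thus \eqref{cyc} holds with $B=2$, and Theorem \ref{main} gives the formula for $D^*$. If $0\in D$, it follows from $N_D(i,g)=N_{D^*}(i,g)+N_{D^*}(i-1,g)$ after adjusting $c$ and $C$.

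Finally let $q$ be prime. Taking the coefficients of $X,\ldots,X^m$ in $-Xf'/f$ defines a homomorphism $U\to\F_q^m$, which sends $1-xX$ to $(x,x^2,\ldots,x^m)$. As $n^*>m$, these vectors generate $\F_q^m$ by Vandermonde's determinant. Since $\#U=q^m$, we conclude that $G=U$ and that the homomorphism is bijective.
\end{proof}

\begin{remark}
For $D=\F_p$ the theorem applies when $m\le c\min(i,p-i)/(\log p)^6$. In the other direction, all $p^m$ values can occur only if $m\le\min(i,p-i)$ and $m\le p/\log_2p$. The results of \cite{CW,LW10,LW20,GL} rest on Weil's bound $(m-1)\sqrt q$ for character sums, which is trivial for $m\ge\sqrt q+1$.

Over other fields $G$ can be smaller than $U$. For instance, if $q=r^2$ and $m>r$, then $\sum_{x\in S}x^{r+1}$ always lies in $\F_r$. The theorem shows that in its range membership of $G$ is the only obstruction.

The case $m=1$ is the subset sum problem for multiplicative subgroups, which Zhu and Wan \cite{ZW} studied for subgroups of order beyond $\sqrt q$. Theorem \ref{moment} reaches subgroups of order $C\log q\,(\log\log q)^5$, while a set with fewer than $\log_2q$ elements has fewer than $q$ subsets.
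\end{remark}

The Reed--Solomon code of dimension $k$ on $D$ consists of the functions on $D$ given by polynomials of degree less than $k$. We can now count the codewords at each distance from a word of degree $k+m$. The main term below is that of Li and Wan \cite{LW20}, and what is new is the range of $m$.

\begin{theorem}\label{code}
Let $q=p$ be prime, and let $f\in\F_p[X]$ have degree $k+m$. Suppose that $\kappa=\min(k,n-k-m)\ge Ch(\log h)^5$. For $0\le r\le k+m$, the number of codewords which agree with $f$ at exactly $r$ points of $D$ is
\[
A_r=\binom nrp^{k-r}\Bigg(\sum_{j=0}^{k+m-r}\binom{n-r}j(-p)^{-j}+\varepsilon_r\Bigg),\qquad|\varepsilon_r|\le3\exp\Big(-\frac{c\kappa}{h(\log h)^3}\Big).
\]
In particular, the distance from $f$ to the code is exactly $n-k-m$.
\end{theorem}

\begin{proof}
We may assume that $f$ is monic. The number $W_s=\sum_r\binom rsA_r$ counts the pairs $(S,u)$ where $S\subseteq D$ has size $s$, $\deg u<k$, and $f-u$ vanishes on $S$. It is zero for $s>k+m$. For $s\le k$, interpolation gives $W_s=\binom nsp^{k-s}$.

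Let $k<s\le k+m$. For a monic polynomial $R$, write $\tilde R$ for the class of $X^{\deg R}R(1/X)$ in $U$. A pair $(S,u)$ corresponds to a factorization $f-u=R\prod_{x\in S}(X-x)$ with $R$ monic of degree $k+m-s$. The condition $\deg u<k$ says that $\prod_{x\in S}(1-xX)=\tilde f/\tilde R$. There are $p^{k+m-s}$ choices of $R$, so Theorem \ref{moment} gives
\[
W_s=\sum_RN_D(s,\tilde f/\tilde R)=(1+\delta_s)\binom nsp^{k-s},\qquad|\delta_s|\le\exp\Big(-\frac{c\kappa}{h(\log h)^3}\Big).
\]
Insert this into $A_r=\sum_j(-1)^j\binom{r+j}rW_{r+j}$. The formula follows from the identity $\binom{r+j}r\binom n{r+j}=\binom nr\binom{n-r}j$ and the bound $\sum_j\binom{n-r}jp^{-j}\le(1+1/p)^p<3$. For large $C$ it shows that $A_{k+m}>0$, which gives the distance.
\end{proof}

We end with two problems in which the orbit may be traversed more than once.

\begin{theorem}\label{waring}
Let $p\ge5$ be prime, and let $\gamma\in\F_p^*$ have order $\ell\ge2$. Put $h=\lceil\log_2p\rceil$, $B=\max(2,p^{1/\varphi(\ell)})$ and $L=B^2h(\log h)^3$.
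\begin{enumerate}
\item[(i)] If $i\ge CL(\log L)^2$, then every element of $\F_p$ is a sum of $i$ powers of $\gamma$.
\item[(ii)] Let $Z_0=0$ and $Z_{j+1}=\gamma Z_j+\xi_j$, where the $\xi_j\in\F_p$ are independent and identically distributed. Suppose that two distinct values each have probability at least $\beta>0$. If $\beta s\ge CL(\log L)^2$, then
\[
\big|p\cdot\Pr(Z_s=g)-1\big|\le\exp(-c\beta s/L)\qquad\text{for all }g\in\F_p.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take $G=\F_p$, and let $T$ be multiplication by $\gamma$. A cyclotomic polynomial vanishes at $\gamma$ only if its index is a multiple of $\ell$, so \eqref{cyc} holds. Part (i) is Theorem \ref{main} with $a=1$ and $n=2i$.

For (ii), let $a$ be the difference of the two values. From $|\cos\pi x|\le1-4\|x\|^2$ we get
\[
\big|\mathbf{E}\,\e(\chi(\gamma^j\xi_0))\big|\le1-2\beta+2\beta\,|\cos\pi\chi(a_j)|\le\exp\big(-8\beta\|\chi(a_j)\|^2\big).
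\]
Hence $|\mathbf{E}\,\e(\chi(Z_s))|\le\exp(-\beta E_s(\chi))$. Fourier inversion and Lemma \ref{sum} complete the proof.
\end{proof}

\begin{remark}
If $\varphi(\ell)\ge\log p$, then $L(\log L)^2=O(\log p\,(\log\log p)^5)$. More generally, fix $\delta>0$ and let $\ell\ge\log p/(\log\log p)^{1-\delta}$. Since $\varphi(\ell)\gg\ell/\log\log\ell$, we then have $L(\log L)^2=(\log p)^{1+o(1)}$. In this range Konyagin \cite{Kon} proved (i) with $(\log p)^{2+o(1)}$ summands, and his estimate gives the same exponent in (ii); see \cite{BV}. Breuillard and Varj\'u \cite{BV} obtained mixing in time $O(\log p)$ for most $p$ and most $\gamma$, assuming the Riemann hypothesis for Dedekind zeta functions. Theorem \ref{waring} is unconditional and holds for each $p$ and $\gamma$.

The exponent $1$ cannot be lowered. Part (i) requires $\ell^i\ge p$, and $\ell$ may be about $\log p$. For steps in $\{0,1\}$, part (ii) requires $2^s\ge p$. We do not expect the remaining logarithmic factors in our theorems to be optimal.
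\end{remark}

\section{Acknowledgements}

The starting identity \eqref{gen} is taken from Kosters \cite{Kos}. The idea of using linear recurrences and Dobrowolski's theorem to show that a single character cannot stay small along a geometric progression is Konyagin's \cite{Kon}. Lemma \ref{key} is a counterpart for sublattices of every rank. The lattices $M_t$ are steps of the canonical filtration of Stuhler \cite{Stu} and Grayson \cite{Gra}, and Lemma \ref{funct} is the usual functoriality of that filtration. The passage from determinants to Gaussian sums is entirely due to Regev and Stephens-Davidowitz \cite{RS}.

\begin{thebibliography}{99}

\bibitem{BV} E. Breuillard and P. P. Varj\'u, \emph{Cut-off phenomenon for the $ax+b$ Markov chain over a finite field}, Probab. Theory Related Fields 184 (2022), 85--113.

\bibitem{CW} Q. Cheng and D. Wan, \emph{On the list and bounded distance decodability of Reed--Solomon codes}, SIAM J. Comput. 37 (2007), 195--209.

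\bibitem{CPR} T. Cochrane, C. Pinner and J. Rosenhouse, \emph{Bounds on exponential sums and the polynomial Waring problem mod $p$}, J. London Math. Soc. (2) 67 (2003), 319--336.

\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.

\bibitem{GL} Z. Gao and J. Li, \emph{Improved error bounds for the distance distribution of Reed--Solomon codes}, arXiv:2205.02277.

\bibitem{Gra} D. R. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984), 600--634.

\bibitem{Kon} S. V. Konyagin, \emph{Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. 198 (1992), 111--124.

\bibitem{Kos} M. Kosters, \emph{The subset sum problem for finite abelian groups}, J. Combin. Theory Ser. A 120 (2013), 527--530.

\bibitem{LW08} J. Li and D. Wan, \emph{On the subset sum problem over finite fields}, Finite Fields Appl. 14 (2008), 911--929.

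\bibitem{LW10} J. Li and D. Wan, \emph{A new sieve for distinct coordinate counting}, Sci. China Math. 53 (2010), 2351--2362.

\bibitem{LW12} J. Li and D. Wan, \emph{Counting subset sums of finite abelian groups}, J. Combin. Theory Ser. A 119 (2012), 170--182.

\bibitem{LW20} J. Li and D. Wan, \emph{Distance distribution in Reed--Solomon codes}, IEEE Trans. Inform. Theory 66 (2020), 2743--2750.

\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes}, North-Holland, 1977.

\bibitem{RS} O. Regev and N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. (2) 199 (2024), 1--49.

\bibitem{Stu} U. Stuhler, \emph{Eine Bemerkung zur Reduktionstheorie quadratischer Formen}, Arch. Math. (Basel) 27 (1976), 604--610.

\bibitem{ZW} G. Zhu and D. Wan, \emph{An asymptotic formula for counting subset sums over subgroups of finite fields}, Finite Fields Appl. 18 (2012), 192--209.

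\end{thebibliography}

\end{document}
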